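\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\nc}[2]{\langle #1\rangle_{#2}}

\begin{document}

\title[Semigroup orbits on $\T^d$]{Semigroup orbits on $\T^d$: a density criterion and an effective rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

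\begin{abstract}
Let $S$ be a finitely generated multiplicative semigroup of positive integers. We show that all totally irrational points of $\T^d$ have dense $S$-orbits if and only if $S$ has rank at least $d+1$ and, for any $d-1$ primes, some element $s>1$ of $S$ is divisible by none of them. In that case the density is effective: either $\{sx:s\in S,\ s\le N\}$ is $\epsilon$-dense, or $x$ is within $H/N$ of a rational hyperplane of height at most $H$, where $H$ is an explicit function of $\epsilon$ and $d$.
\end{abstract}

\maketitle

\section{Introduction and backgrounds}

\subsection{Backgrounds}
A multiplicative semigroup $S$ of positive integers acts on $\T^d=\R^d/\Z^d$ by multiplying all coordinates at once. We ask when an orbit $Sx$ is dense. On the circle the answer is classical \cite{Fu}.

\begin{thm}[Furstenberg]\label{FU}
If $S$ contains two multiplicatively independent integers, then $Sx$ is dense in $\T$ for every irrational $x$.
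\end{thm}

A \emph{rational hyperplane} is a set $\{x\in\T^d:m\cdot x=0\}$ with $m\in\Z^d\setminus\{0\}$. These sets are invariant, so for $d\ge2$ Berend's theorems on irreducible actions \cite{B83,B84} do not apply. A point is \emph{totally irrational} if it lies on no rational hyperplane, that is, if $1,x_1,\dots,x_d$ are linearly independent over $\Q$.

A question of Meiri and Peres \cite[Question 5.2]{MP}, as reformulated by Maucourant, asks whether such points have dense orbits. Maucourant \cite[Theorem 2]{M} found counterexamples whenever $S$ has $q$ generators and $d\ge 2q$. Lindenstrauss and Wang \cite{LW} classified the topological self-joinings of totally irreducible Cartan actions by toral automorphisms in rank at least three, and found an exceptional orbit closure in rank two. They announced an analogue on $\T^2$ for three pairwise coprime integers, and noted that it fails if the three have a common factor. By a different method, Yu \cite{Yu} proved the following.

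\begin{thm}[Yu]\label{YU}
Every totally irrational point of $\T^2$ has a dense orbit under $S=\langle2,3,5\rangle$.
\end{thm}

Theorem \ref{FU} was made effective by Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV}; see also \cite{GM}, and \cite{W1} for irreducible actions on tori. Yu points out that the proof of Theorem \ref{YU} gives no rate, and we know of no earlier effective form of that theorem.

\subsection{Main results}

\begin{ques}
For which pairs $(S,d)$ does Theorem \ref{YU} hold, and how quickly do the orbits become dense?
\end{ques}

Two numbers decide the first part. The \emph{rank} $r(S)$ is the largest number of multiplicatively independent elements of $S$. The \emph{covering number} $\tau(S)$ is the least size of a set of primes such that every $s\in S$ with $s>1$ is divisible by one of them. Both can be read off from a list of generators.

\begin{thm}\label{MAIN}
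Let $S$ be finitely generated and let $d\geq 1$. The following are equivalent.
\begin{enumerate}
\item[(i)] Every totally irrational point of $\T^d$ has a dense $S$-orbit.
\item[(ii)] $r(S)\ge d+1$ and $\tau(S)\ge d$.
\item[(iii)] Every closed $S$-invariant set other than $\T^d$ lies in a finite union of rational hyperplanes.
\end{enumerate}
\end{thm}

The positive direction comes from a quantitative statement. We write $\exp^{(K)}$ and $\log^{(K)}$ for $K$-fold iterates. A set is \emph{$\epsilon$-dense} if it meets every open ball of radius $\epsilon$.

\begin{thm}\label{EFF}
Let $S$ be finitely generated, with $r(S)\ge d+1$ and $\tau(S)\ge d$. There is an effective $\epsilon_0=\epsilon_0(S,d)>0$ with the following property. Let $0<\epsilon<\epsilon_0$ and
\[
H=\exp^{(K)}(1/\epsilon),\qquad K=4\cdot3^{d+1}.
\]
Then for every $x\in\T^d$ and every $N\ge1$, either $\{sx:s\in S,\ s\le N\}$ is $\epsilon$-dense in $\T^d$, or there is $m\in\Z^d$ with
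\[
0<|m|\le H,\qquad \|m\cdot x\|\le H/N.
\]
\end{thm}

We prove that (i) implies (ii) in Section \ref{S:neg}. The proofs of both theorems are completed in Section \ref{S:final}.

\begin{rem}
For $d=1$, condition (ii) is exactly Furstenberg's hypothesis. For pairwise coprime generators it asks for at least $d+1$ of them. Hence Theorem \ref{YU} fails for $\langle2,3\rangle$ on $\T^2$ and for $\langle2,3,5\rangle$ on $\T^3$, $\T^4$, $\T^5$, the cases left open in \cite{Yu}.
\end{rem}

\begin{rem}
Coprimality is not needed. The semigroup $\langle6,10,15\rangle$ satisfies (ii) with $d=2$, although no two of its elements greater than $1$ are coprime. For any $d\ge2$, the products of $d$ out of $2d-1$ given primes generate such an example on $\T^d$. Finite generation is needed for (i) to imply (ii), as the even numbers show.
\end{rem}

\begin{rem}
The dependence on $N$ in Theorem \ref{EFF} is optimal, as points with $x_1=1/(4N)$ show. We do not expect the dependence on $\epsilon$ to be optimal. At least one exponential is necessary, because $S$ has only $O((\log N)^{r(S)})$ elements up to $N$. For $d=1$ the rate in \cite{BLMV} involves only three logarithms and is better than ours. We do not know whether $K$ can be taken independent of $d$.
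\end{rem}

We record two consequences. The first applies, for instance, to totally irrational points with algebraic coordinates.

\begin{cor}\label{COR1}
Let $S$, $d$, $K$ be as in Theorem \ref{EFF}. Suppose that there are $a,b>0$ with $\|m\cdot x\|\ge a|m|^{-b}$ for all $m\neq0$. Then for all large $N$ and all $\alpha\in\T^d$,
\[
\min_{s\in S,\ s\le N}\|sx-\alpha\|\le \frac{2}{\log^{(K)}N}.
\]
\end{cor}

\begin{cor}\label{COR2}
Let $S$, $d$ be as in Theorem \ref{EFF} and let $A\subset\T^d$ be closed and $S$-invariant. Then for some $s\in S$ the set $sA$ is a finite union of rational translates of subtori.
\end{cor}

The factor $s$ cannot be omitted, for a reason observed in \cite{M}. One may take the $\langle2,3,5\rangle$-orbit closure of $(\alpha,1/6)$, where $\alpha$ is irrational and has a non-dense $\times5$ orbit.

Here is the plan for Theorem \ref{EFF}. After lifting to a solenoid, the exponents at which a linear form $m\cdot sx$ is small make up a union of polyhedra. Suppose that the orbit misses a ball. We show that the polyhedra of forms of bounded height cover all exponents. As in \cite{LW}, we move in directions that act isometrically at some places. The main new step is a maximum principle, Lemma \ref{MAXP}, which keeps such directions available when $r(S)\ge d+1$. Brouwer's fixed point theorem and the condition $\tau(S)\ge d$ then replace the cover by a single polyhedron.

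\section{Notations}

\begin{itemize}
\item From now on $S$ is finitely generated and contains $1$. It generates a group $\Gamma\subset\Q_{>0}$ of rank $r=r(S)$. The letters $c,C$ denote positive effective constants that depend only on $S$ and $d$ and may change from line to line. Numbered constants are fixed. \emph{The parameters $\Lambda$, $1/\epsilon$ and $1/\delta$ are always assumed to exceed a suitable constant of this kind.} We put $F=\exp^{(4)}$ and write $F^k$ for its $k$-th iterate. On $\Z^d$ we use the maximum norm $|\cdot|$, and on $\T^d$ the corresponding distance $\|\cdot\|$ to $0$.

\item Let $P$ be the set of primes dividing some element of $S$. A \emph{place} is an element of $P\cup\{\infty\}$. Put
\[
\A=\R\times\prod_{p\in P}\Q_p,\qquad \cO=\Z[1/p:p\in P],\qquad X=\A/\cO .
\]
Here $\cO$ is embedded diagonally. It is discrete, with fundamental domain $\mathcal F=[0,1)\times\prod\Z_p$. The group $\Gamma$ acts on $X$ by automorphisms. For $z\in\A$ we write $|z_v|$ for the $v$-adic absolute value of $z_v$, and $|z|=\max_v|z_v|$. A \emph{lift} of $\alpha\in X$ is a representative in $\A$, and $\|\alpha\|$ is the least size of a lift. The product formula gives
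\begin{equation}\label{prod}
\prod_v|\xi|_v\ge1\qquad(\xi\in\cO\setminus\{0\}).
\end{equation}

\item With $\{\cdot\}_p$ the $p$-adic fractional part, $\Pi(z)=z_\infty-\sum_p\{z_p\}_p$ defines a surjective homomorphism $\Pi:X\to\T$. We apply it to $X^d$ coordinatewise. Its kernel $\{0\}\times\prod\Z_p$ is torsion-free. We put $\chi(z)=e^{2\pi i\Pi(z)}$, so that $|\chi(z)-1|\le2\pi|z|$.

\item For $\gamma\in\Gamma$ let $[\gamma]=(\log|\gamma|_v)_v$, and let $h(\gamma)$ be the Euclidean length of this vector. These vectors form a lattice in their real span $V$, which has dimension $r$. On $V$ we have $\sum_vt_v=0$, and no coordinate vanishes identically. Each $t\in V$ is within a constant $C_0$ of some $[\gamma]$; such a $\gamma$ is a \emph{rounding} of $t$. We put $|z|_t=\max_v|z_v|e^{t_v}$, so that $|\gamma z|=|z|_{[\gamma]}$.

\item Given $\delta$, put $J=\lceil\delta^{-3}\rceil$. On $\T^n$ with $n\le d$, let $\cK_\delta$ be the multiple of $\prod_i\cos^{2J}(\pi x_i)$ with integral $1$. The normalising factor is at most $(2J+1)^n$. Therefore
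\begin{equation}\label{kernel}
\cK_\delta(x)=\sum_{|m|\le J}\widehat\cK(m)e^{2\pi i m\cdot x},\qquad 0\le\cK_\delta(x)\le\tfrac14\ \text{ if }\|x\|\ge\delta,
\end{equation}
where $0\le\widehat\cK(m)=\widehat\cK(-m)\le\widehat\cK(0)=1$.
\end{itemize}

We use two standard arithmetic facts.

\begin{enumerate}
\item[(A1)] Let $g\ne1$ be a positive rational which is a unit at each prime of a finite set $E$. There is an integer $Q_0$ such that, for all $n\ge1$, the closure of $\{g^{nk}:k\ge1\}$ in $\prod_{p\in E}\Z_p^\times$ contains $\prod_{p\in E}(1+nQ_0\Z_p)$. To see this, take $p$-adic logarithms of a power of $g$ and use the density of $\Z$ in $\prod\Z_p$.

\item[(A2)] Fix multiplicatively independent $g_1,g_2\in\Gamma$. For $A\ge2$, every point of $[-A,A]$ is within $1/A$ of some $a\log g_1+b\log g_2$ with integers $|a|,|b|\le A^C$. Indeed, Baker's theorem \cite[Theorem 3.1]{Ba} gives $|a\log g_1+b\log g_2|\ge(2+|a|+|b|)^{-C}$ for $(a,b)\ne0$. By the pigeonhole principle, one such form with $|a|,|b|\le CA$ therefore lies in $[A^{-C},A^{-1}]$, and we take its multiples.
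\end{enumerate}

\section{Non-dense orbits}\label{S:neg}

Both constructions in this section rest on the following observation.

\begin{lma}\label{BAIRE}
Let $O$ be a non-dense subset of a torus, and let $\cR\ne\emptyset$ be a set of points whose $S$-orbits lie in $O$. Suppose that, for each rational hyperplane, the points of $\cR$ outside it are dense in $\cR$. Then some totally irrational point has a non-dense orbit.
\end{lma}

\begin{proof}
By Baire's theorem $\overline\cR$ contains a totally irrational point. Its orbit lies in $\overline O$.
\end{proof}

The first construction is an economical version of Maucourant's. Each prime is looked after by one coordinate, and one spare coordinate is free to move.

\begin{lma}\label{NEG1}
If $\tau(S)\le d-1$, then some totally irrational point of $\T^d$ has a non-dense orbit.
\end{lma}

\begin{proof}
Choose primes $p_1,\dots,p_{d-1}$ such that each $s>1$ in $S$ is divisible by one of them. Let $O=\{x:\min_i\|x_i\|<1/4\}$. Let $\cR$ consist of the points $x$ with $Sx\subset O$ for which, after a permutation of the coordinates, $x_j\in\Z[1/p_j]$ for all $j<d$. We call the remaining coordinate free. Note that $0\in\cR$.

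Let $x\in\cR$. Since $S$ is finitely generated, all but finitely many $s\in S$ annihilate one of the non-free coordinates. As $O$ is open, a small change in the free coordinate keeps $x$ in $\cR$. By such a change we can move the free coordinate into any given $\Z[1/p_j]$, after which $x_j$ may be regarded as free. So any coordinate can be made free and then moved. In this way we can leave any rational hyperplane, and Lemma \ref{BAIRE} applies.
\end{proof}

The second construction uses $d+1$ linear forms with sum zero. This device comes from the rank two example in \cite[Section 6]{LW}.

\begin{lma}\label{NEG2}
If $S=\langle b_1,\dots,b_d\rangle$ with pairwise coprime $b_i>1$, then some totally irrational point of $\T^d$ has a non-dense orbit.
\end{lma}

\begin{proof}
For $d=1$ take $\sum_nb_1^{-n^2}$. Let $d\ge2$, and identify $\T^d$ with $\{x\in\T^{d+1}:x_0+\dots+x_d=0\}$. The open subset $O$ where $\min_i\|x_i\|<1/4$ is not dense, since this torus has a point with all coordinates in $\{1/2,1/3\}$. For each $j$ apply (A1) to $b_j$ and the primes dividing the other generators. Let $Q$ be the product of the resulting integers $Q_0$.

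Let $\cR$ consist of the points $x$ with $Sx\subset O$ which, after a permutation of the coordinates, have the form
\begin{equation}\label{form}
x_i=\frac{a_i}{b_i^{n_i}}\quad(1\le i\le d),\qquad x_0=\frac wB,\qquad B=\prod_i b_i^{n_i},\qquad w\equiv1\bmod\gcd(Q,B),
\end{equation}
with integers $a_i$, $w$ and $n_i\ge0$. Again $0\in\cR$.

Take such a point, fix $1\le j\le d$, and put $D=B/b_j^{n_j}$. Modulo $D$, the integer $w$ is congruent to an element of $1+Q\Z$, and hence to a power of $b_j$. So there are arbitrarily large $n$ with $wb_j^{n-n_j}\equiv1\bmod D$. Put $\eta=1/(b_j^nD)$ and define $x'$ by changing two coordinates:
\[
x_0'=x_0-\eta\in b_j^{-n}\Z,\qquad x_j'=x_j+\eta=\frac{1+a_jb_j^{n-n_j}D}{b_j^nD}.
\]
For large $n$ this point has the form \eqref{form}, with the coordinates $0$ and $j$ interchanged.

We check that $sx'\in O$ for every $s=\prod b_i^{k_i}$. If $k_i\ge n_i$ for some $i\ne j$, then $sx_i'=0$. Assume that $k_i<n_i$ for all $i\neq j$.
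\begin{itemize}
\item If $k_j\ge n$, then $sx_0'=0$.
\item If $n_j\le k_j<n$, then $\|sx_j'\|\le s\eta\le1/(b_1\cdots b_d)\le1/6$.
\item The elements with $k_j<n_j$ form a finite set independent of $n$. For these $sx'\in O$ once $n$ is large, because $sx\in O$.
\end{itemize}
Thus $x'\in\cR$. Any rational hyperplane can be written as $m_1x_1+\dots+m_dx_d=0$ with some $m_j\ne0$, and our move changes the left side by $m_j\eta$. So Lemma \ref{BAIRE} applies.
\end{proof}

\begin{proof}[Proof that (i) implies (ii) in Theorem \ref{MAIN}]
Suppose that (ii) fails. By Lemma \ref{NEG1} we may assume that $\tau=\tau(S)\ge d\ge r$. Take primes $p_1,\dots,p_\tau$ as in the definition of $\tau$. By minimality, for each $i$ some $s_i\in S$ is divisible by $p_i$ and by no other $p_j$. These elements are multiplicatively independent, so $\tau=d=r$. Hence every $s\in S$ equals $\prod s_i^{t_i}$ with rational $t_i$, and the $p_i$-adic valuation shows that $t_i\ge0$.

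A common prime factor of $s_i$ and $s_j$, with $i\ne j$, would then divide every $s\in S$ that is divisible by $p_i$ or $p_j$. This contradicts the minimality of $\tau$, so the $s_i$ are pairwise coprime. Write $s_i$ as a power of an integer $b_i$ which is not a perfect power. Then $S\subset\langle b_1,\dots,b_d\rangle$, and (i) fails by Lemma \ref{NEG2}.
\end{proof}

In the rest of the paper we assume that $r\ge d+1$ and $\tau(S)\ge d$.

\section{Flats and an effective Furstenberg argument}

\begin{defn}
A \emph{flat} is a non-zero subspace $W\subset V$ defined by the vanishing of a set of coordinates, possibly the empty set. A place $v$ is \emph{central} for $W$ if $t_v=0$ on $W$. For $z\in\A$ we put
\[
\nc zW=\max\{|z_v|:v\text{ is not central for }W\}.
\]
We write $\gamma\sim W$ if $c\le|\gamma|_v\le C$ at all central places, or equivalently if $[\gamma]$ is within distance $C$ of $W$.
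\end{defn}

There are finitely many flats, so constants may depend on the flat. We first show that multipliers near $W$ spread out the central components of a point.

\begin{lma}\label{AVG}
Let $W$ be a flat and let $A\ge2$.
\begin{enumerate}
\item[(a)] Some $g\in\Gamma$ has $|g|_v>1$ at all central places.
\item[(b)] Let $q\le A$ be a positive integer with no prime factor in $P$. There is a probability measure $\nu$ on the elements $\gamma\sim W$ with $h(\gamma)\le A^C$ and $\gamma\equiv1\bmod q$, such that
\[
\Big|\int\chi(\gamma z)\,d\nu(\gamma)\Big|\le\frac{Cq}{|z|}
\]
whenever $\nc zW=0$ and $0<|z|\le A$.
\item[(c)] If $v$ is central, there are at least $cA$ elements $\gamma\sim W$ with $h(\gamma)\le A^C$ whose mutual $v$-adic distances are at least $1/A$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $\Gamma_0$ be the group of elements of $\Gamma$ that are units at all central primes. The conditions $t_p=0$ are rational with respect to the lattice $[\Gamma]$, so the span of $[\Gamma_0]$ contains $W$. In particular we can fix $g_0>1$ in $\Gamma_0$. If $\infty$ is central, then $[g_0]\notin W$, and so $\Gamma_0$ has rank at least two.

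For (a), take $g=g_0^n/s$, where $s\in S$ is divisible by every prime in $P$ and $n$ is large.

For (b), let $Q=\prod p^{k_p}$, the product being over central primes, with $A\le p^{k_p}<pA$. For $\gamma\in\Gamma_0$ and $z$ as in the statement we have $\chi(\gamma z)=e^{2\pi i\gamma z_\infty}\omega(\gamma)$, where $\omega(\gamma)$ depends only on $\gamma$ modulo $Q$. Let $\varphi$ be Euler's function, and choose $n$ uniformly in $\{1,\dots,\varphi(Q)\}$. Then $g_0^{n\varphi(q)}$ is uniformly distributed in a subgroup of $(\Z/Q\Z)^\times$. By (A1) this subgroup contains the image of $\prod(1+\varphi(q)Q_0\Z_p)$. If $|z_p|>qQ_0$ for some prime $p$, then $\omega$ has mean zero on each coset of that image. If $\infty$ is not central, we may therefore take $\nu$ to be the law of $g_0^{n\varphi(q)}$.

If $\infty$ is central, choose also $u$ uniformly in $[1,2]$, independently of $n$. By (A2) there is $\beta=\beta(n,u)\in\Gamma_0$ with $h(\beta)\le A^C$ such that
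\[
\gamma=g_0^{n\varphi(q)}\beta^{\varphi(qQ)}
\]
satisfies $|\gamma-u|\le A^{-2}$. Let $\nu$ be the law of $\gamma$. Up to an error $2\pi/A$, the integral in (b) is the product of the above mean of $\omega$ and $\int_1^2e^{2\pi iuz_\infty}du$. The second factor has modulus at most $\min(1,1/|z_\infty|)$. This proves (b).

For (c), take $q=1$. The support of $\nu$ meets at least $cA$ classes modulo $p^{k_p}$ for each central prime $p$. If $\infty$ is central, it also comes within $A^{-2}$ of every point of $[1,2]$.
\end{proof}

The next lemma is an effective analogue, on $X$, of Wang's theorem on non-hyperbolic actions \cite{W2}. The proof follows the scheme of \cite{BLMV}, with box counting in place of entropy as in \cite{GM}.

\begin{lma}\label{ONE}
Let $W$ be a flat with $\dim W\ge2$, let $\alpha\in X$, and let $R\ge F(\Lambda)$. Then one of the following holds.
\begin{enumerate}
\item[(a)] For some integer $1\le q\le F(\Lambda)$, the point $q\alpha$ has a lift $z$ with $|z|\le F(\Lambda)$ and $\nc zW\le e^{-cR}$.
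\item[(b)] There is $\gamma\sim W$ with $h(\gamma)\le R$ and $\|\gamma\alpha\|\le1/\Lambda$.
\end{enumerate}
\end{lma}

\begin{proof}
For each non-central $v$, choose a unit vector $u_v\in W$ and $\kappa_v>0$ such that $t_v=\kappa_v\,u_v\cdot t$ on $W$. Since $\dim W\geq2$, the space $W_v=\{t\in W:t_v=0\}$ is a flat.

Let $a,b\ge0$. Suppose that $|z|\le1$ and that $|z_w|\le e^{-\kappa_wa}$ for all non-central $w$. If $\gamma$ is a rounding of $(a+b)u_v$, then
\begin{equation}\label{push}
|\gamma z|\le Ce^{Cb},\qquad\nc{\gamma z}{W_v}\le Ce^{Cb-ca},\qquad|\gamma z_v|\ge ce^{\kappa_v(a+b)}|z_v|.
\end{equation}
The middle bound holds because $u_w\cdot u_v<1$ whenever $w$ is not central for $W_v$.

Put $\ell=C_1\log\Lambda$, $n=\Lambda^{C_2}$ and $D=e^{C_3n}$, where $C_1,C_2,C_3$ are large and chosen in this order. The constants $c,C$ below do not depend on them.

\emph{Step 1: a small difference.} We can cover $X$ by $e^{CD}$ sets of diameter $e^{-D}$. By the pigeonhole principle there are $\gamma_1>\gamma_2$, with $\gamma_i\sim W$ and $h(\gamma_i)\le e^{CD}$, such that $(\gamma_1-\gamma_2)\alpha$ has a lift $z$ with $|z|\le e^{-D}$. Let $s$ be the least common denominator of $\gamma_1,\gamma_2$, and let $q=s(\gamma_1-\gamma_2)$. Both are at most $\exp(e^{CD})\le F(\Lambda)$. Put
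\[
a_1=\min_{w\text{ non-central}}\kappa_w^{-1}\log(1/|z_w|)\in[cD,\infty].
\]
If $a_1\ge R/2$, then (a) holds with the lift $sz$.

Assume that $a_1<R/2$, and let $v$ attain the minimum. Let $\gamma_3$ be a rounding of $a_1u_v$ and put $z'=\gamma_3z$. By \eqref{push},
\[
|z'|\le C,\qquad\nc{z'}{W_v}\le Ce^{-cD},\qquad|z'_v|\ge c.
\]
Let $G$ be the set given by Lemma \ref{AVG}(c) for $W_v$, $v$ and $A=e^{\kappa_vn}$. For $\gamma\in G$ we have $h(\gamma)\le e^{Cn}$, so $|\gamma z'|\le C$ if $C_3$ is large. Let $Y\subset\mathcal F$ be the set of lifts of the points $\gamma\gamma_3\gamma_i\alpha$ with $\gamma\in G$ and $i=1,2$.

\emph{Step 2: many points in one box.} For $a\ge0$ we define a partition $\cD_a$ of $\mathcal F$ into boxes. At a non-central place $w$, the sides are the dyadic intervals, or the $p$-adic balls, of the largest diameter not exceeding $e^{-\kappa_wa}$. The central factors are not subdivided. These partitions are nested. Let $M(a)\le Ce^{Ca}$ be the number of boxes of $\cD_a$ that meet $Y$.

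For $\gamma\in G$ we have $\gamma z'=y-y'+\xi$ with $y,y'\in Y$, $\xi\in\cO$ and $|\xi|\le C$. Once $\xi$ and the $\cD_n$-boxes of $y,y'$ are given, $\gamma z'_v$ lies in a set of diameter $2e^{-\kappa_vn}$. This leaves at most $C$ choices of $\gamma$. Hence $M(n)^2\ge ce^{\kappa_vn}$, and so $M(n)\ge e^{cn}M(c_1n)$ for a small constant $c_1$.

Going from $c_1n$ to $n$ in steps of length $\ell$, we find $a_2\in[c_1n,n]$ with $M(a_2+\ell)\ge e^{c\ell}M(a_2)$. Some box of $\cD_{a_2}$ then contains $e^{c\ell}$ boxes of $\cD_{a_2+\ell}$ that meet $Y$. At some non-central place $w$ these boxes have at least $e^{c\ell}$ different sides, with a smaller $c$. If $w=\infty$, we discard every second side. We obtain $y_1,\dots,y_k\in Y$ in one box of $\cD_{a_2}$, with $k\ge e^{c\ell}$ and
\[
|y_{i,w}-y_{j,w}|\ge ce^{-\kappa_w(a_2+\ell)}\qquad(i\ne j).
\]

\emph{Step 3: a second moment.} Let $\gamma_4$ be a rounding of $(a_2+2\ell)u_w$. By \eqref{push}, the differences $z_{ij}=\gamma_4(y_i-y_j)$ with $i\ne j$ satisfy
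\[
|z_{ij}|\le e^{C\ell},\qquad\nc{z_{ij}}{W_w}\le e^{-cn},\qquad|(z_{ij})_w|\ge e^{c\ell}.
\]
Let $Q\le\Lambda^C$ be a product of powers of primes in $P$ with $|Q|_p\le1/\Lambda$ for all $p\in P$. Put $\delta=1/(Q\Lambda)$ and $J=\lceil\delta^{-3}\rceil$. For an integer $0<|m|\le J$, all absolute values of $m/Q$ lie between $\Lambda^{-C}$ and $\Lambda^C$.

Take $\nu$ from Lemma \ref{AVG}(b) for the flat $W_w$, with modulus $1$ and $A=e^{C\ell}$. Expand the square below, and split each $mz_{ij}/Q$ into its central and non-central parts for $W_w$. This gives
\[
\int\Big|\frac1k\sum_i\chi(m\gamma\gamma_4y_i/Q)\Big|^2d\nu(\gamma)\le\frac1k+\Lambda^Ce^{-c\ell}+\Lambda^C\exp(e^{C\ell}-cn)\le\frac1{(4J)^2},
\]
provided that $C_1$ and then $C_2$ are large. By \eqref{kernel} and the Cauchy--Schwarz inequality, the mean of $\cK_\delta(\Pi(\gamma\gamma_4y_i/Q))$ over $\gamma$ and $i$ is at least $1/2$. Hence $\|\Pi(\gamma\gamma_4y_i/Q)\|<\delta$ for some $\gamma$ and $i$.

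The class of $\gamma\gamma_4y_i/Q$ then has a lift in $(-\delta,\delta)\times\prod\Z_p$. Multiplying by $Q$ gives $\|\gamma\gamma_4y_i\|\le1/\Lambda$. Finally, $\gamma\gamma_4y_i$ is a lift of $\gamma'\alpha$ for some $\gamma'\sim W$ with $h(\gamma')\le R/2+e^{CD}\le R$. So (b) holds.
\end{proof}

\section{Corners}

We prove Theorem \ref{EFF} by induction on $d$. Put $K_0=0$ and $K_n=3^{n+1}$ for $n\ge1$, so that the asserted bound is $H=F^{K_d}(1/\epsilon)$. From now on we assume the theorem for $S$ in dimensions $1,\dots,d-1$. For $d=1$ nothing is assumed.

Fix $\epsilon$ and a point $x_*\in\T^d$. We call $y\in X^d$ \emph{$R$-avoiding} if $\|\Pi(\gamma y)-x_*\|\ge\epsilon$ whenever $h(\gamma)\le R$. Put
\[
\Delta_\Lambda(y)=\min_{0<|m|\le\Lambda}\|m\cdot y\|,\qquad H_0=F^{K_{d-1}+1}(1/\epsilon),\qquad\Delta=\Delta_{H_0}.
\]

\begin{defn}
Let $1\le j\le d$. A point $y\in X^d$ is a \emph{$(j,\Lambda,L)$-corner} if there are a flat $W$ of codimension at most $j$ in $V$, linearly independent $m_1,\dots,m_j\in\Z^d$, and lifts $z_i$ of $m_i\cdot y$, such that
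\[
|m_i|\le\Lambda,\qquad 1/\Lambda\le\max_i|z_i|\le\Lambda,\qquad\nc{z_i}W\le1/L.
\]
By convention every point is a $(0,\Lambda,L)$-corner, with flat $V$.
\end{defn}

The aim of this section is to show that avoiding corners are close to rational hyperplanes. The height $H_0$ of these hyperplanes does not depend on $\Lambda$, which is essential for the induction on $j$.

\begin{prop}\label{CORNER}
Let $1\le j\le d$ and $k_j=3^{d-j+1}-2$. If $\Lambda\ge H_0$ and $L\ge F^{k_j}(\Lambda)$, then every $L$-avoiding $(j,\Lambda,L)$-corner $y$ satisfies $\Delta(y)\le1/\Lambda$.
\end{prop}

\begin{lma}\label{BASE}
Proposition \ref{CORNER} holds for $j=d$.
\end{lma}

\begin{proof}
Let $u\in\A^d$ solve the equations $m_i\cdot u=z_i$. Their determinant is a non-zero integer of size at most $\Lambda^C$, and it annihilates $\theta=y-u\in X^d$. Primes in $P$ act invertibly on $X$, so the order $q\le\Lambda^C$ of $\theta$ has no prime factor in $P$. Split $u=u'+u''$ into its central and non-central parts. Then
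\[
\Lambda^{-C}\le|u'|\le\Lambda^C,\qquad|u''|\le\Lambda^C/F(\Lambda).
\]
The group $\Gamma$ acts on $\theta$ through $(\Z/q\Z)^\times$. Hence there is a set $B\subset\Gamma$ with $B\theta=\Gamma\theta$ and $h(\beta)\le Cq$ for $\beta\in B$. Choose $A_0=\exp(\Lambda^{C_4})$ with $C_4\ge1$ and $e^{h(\beta)}\le A_0$ on $B$. Put $A_{n+1}=A_n^{C_5}$, with $C_5$ large.

Let $J=\lceil\epsilon^{-3}\rceil\le\Lambda$. Let $Z_n\subset\Q^d$ be the span of the integer vectors $m$ with $|m|\le J$ and $|m\cdot u'|\le1/A_n$. By Cramer's rule,
\begin{equation}\label{cramer}
|m\cdot u'|\le J^C|m|/A_n\qquad(m\in Z_n\cap\Z^d).
\end{equation}
The lower bound on $|u'|$ therefore shows that $Z_0\ne\Q^d$. The spaces $Z_n$ decrease, so $Z_n=Z_{n+1}$ for some $n<d$. Call this space $Z$.

By Lemma \ref{AVG}(a) there is $g\in\Gamma$ with $h(g)\le C\log A_n$ and $|g|_v\ge A_n^3$ at all central places. If $C_5$ is large, then for $\beta\in B$ and $|m|\le J$,
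\[
|g\beta\,m\cdot u'|\le1/A_n\quad\text{if }m\in Z,\qquad A_n\le|g\beta\,m\cdot u'|\le A_n^C\quad\text{if }m\notin Z.
\]
Take $\nu$ from Lemma \ref{AVG}(b) with modulus $q$ and $A=A_n^C$. Each $\gamma$ in its support fixes $\theta$ and satisfies $h(\gamma g\beta)\le\exp(\Lambda^C)$. In particular $|\gamma g\beta u''|\le1/A_n$. Expanding by \eqref{kernel}, we obtain
\begin{multline*}
\int\cK_\epsilon\big(\Pi(\gamma g\beta y)-x_*\big)\,d\nu(\gamma)\\
=\sum_{m\in Z,\ |m|\le J}\widehat\cK(m)\cos\big(2\pi m\cdot(\Pi(g\beta\theta)-x_*)\big)+O(\Lambda^C/A_n).
\end{multline*}
The left side is at most $1/4$, because $y$ is $L$-avoiding. The term $m=0$ equals $1$, so one of the cosines is negative. Since $gB\theta=\Gamma\theta$, we have shown that for every $\theta'\in\Gamma\theta$ there is an integer vector $m\in Z$ with
\[
|m|\le J,\qquad\|m\cdot(\Pi(\theta')-x_*)\|>1/4.
\]

In particular $k=\dim Z$ satisfies $1\le k<d$. (For $d=1$ this is a contradiction, so there is no such corner.) As $Z$ is spanned by integer vectors of size at most $J$, the lattice $Z\cap\Z^d$ has a basis $b_1,\dots,b_k$ with $|b_i|\le dJ$. The vectors $m$ above have coordinates at most $J^C$ in this basis. Hence the $S$-orbit of $(b_i\cdot\Pi(\theta))_i\in\T^k$ misses the ball of radius $J^{-C}$ about $(b_i\cdot x_*)_i$.

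Apply Theorem \ref{EFF} in dimension $k$ and let $N\to\infty$. We obtain a non-zero $m\in Z\cap\Z^d$ with
\[
\Pi(m\cdot\theta)=0,\qquad|m|\le d^2J\,F^{K_{d-1}}(J^C)\le H_0 .
\]
As $\ker\Pi$ is torsion-free, $m\cdot\theta=0$. By \eqref{cramer}, $\|m\cdot y\|\le|m\cdot u'|+|m\cdot u''|\le1/\Lambda$.
\end{proof}

We will need to know that linear relations pass to small lifts.

\begin{lma}\label{REL}
Let $t\in V$ and $y\in X^d$. Let $m_1,\dots,m_k$ be a list of non-zero integer vectors with $|m_i|\le\Lambda$, and let $z_i$ be lifts of $m_i\cdot y$ with $|z_i|_t\le\Lambda$. Suppose that at some place $v$ we have $|z_{i,v}|e^{t_v}\le2e^{-\Lambda}$ for all $i$. Then $m_i=m_j$ implies $z_i=z_j$. If the list is linearly dependent, there are integers $|\mu_i|\le\Lambda^C$, at least one and at most $d+1$ of them non-zero, with
\[
\sum\mu_im_i=0,\qquad\sum\mu_iz_i=0 .
\]
\end{lma}

\begin{proof}
For a dependent list, Cramer's rule gives a relation $\sum\mu_im_i=0$ of this size. For any such relation, including $m_i-m_j=0$, the element $\xi=\sum\mu_iz_i$ lies in $\cO$. Moreover $\prod_w|\xi|_w=\prod_w|\xi|_we^{t_w}\le\Lambda^Ce^{-\Lambda}<1$. So $\xi=0$ by \eqref{prod}.
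\end{proof}

Multiplication by an integer $\mu\neq0$ changes each absolute value by a factor between $1/|\mu|$ and $|\mu|$. Thus no non-zero lift occurring in such a relation can be $e^\Lambda/2$ times as large as each of the others that occur. To exploit this, we list the vectors $0<|m|\le\Lambda$ in some order and give the $i$-th one the \emph{weight} $w_m=e^{i\Lambda}$. Different weights differ by a factor of at least $e^\Lambda$, and $1\le w_m\le\exp(\Lambda^C)$.

The next lemma says that if $\Delta$ takes both large and very small values along the flat of a corner, then it is still large at some corner of higher order.

\begin{lma}[Maximum principle]\label{MAXP}
Let $0\le j<d$, $\Lambda\ge H_0$ and $R\ge L\ge F(\Lambda)$. Let $y$ be a $(j,\Lambda,F(R))$-corner with flat $W$. Suppose that
\[
\Delta(y)>1/\Lambda,\qquad\Delta(\gamma_0y)\le1/F(L)
\]
for some $\gamma_0\sim W$ with $h(\gamma_0)\le R$. Then there are $j<j'\le d$ and $\gamma\in\Gamma$ with $h(\gamma)\le3R$, such that $\gamma y$ is a $(j',F(\Lambda),L)$-corner and $\Delta(\gamma y)>1/F(\Lambda)$.
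\end{lma}

\begin{proof}
Let $m_i,z_i$, for $1\le i\le j$, be the data of the corner $y$. Let $\cR$ be the set of pairs $\rho=(m,\zeta)$, where $0<|m|\le H_0$ and $\zeta$ is a lift of $m\cdot y$ with $|\zeta_v|\le e^{-\Lambda}$ at all central places. For $t\in W$ put
\[
\Psi_t(\zeta)=\sum_{v\text{ non-central}}|\zeta_v|e^{t_v},\qquad\psi_\rho(t)=e^\Lambda w_m\Psi_t(\zeta),\qquad\Phi(t)=\sum_{\rho\in\cR}\max(2-\psi_\rho(t),0)^3 .
\]
The last sum is locally finite because $\cO$ is discrete. So $\Phi$ is a $C^2$ function on $W$.

\emph{Step 1: choosing a point.} Since $\Delta(y)>1/\Lambda$, we have $\Phi(0)=0$. Let $t_0\in W$ be within distance $C$ of $[\gamma_0]$. Since $\Delta(\gamma_0y)\le1/F(L)$, some $\rho\in\cR$ has $\psi_\rho(t_0)\le F(L)^{-1/2}$. As $\psi_\rho(t)\le e^{|t-t_0|}\psi_\rho(t_0)$, it follows that $\Phi>1$ on the ball of radius $e^L$ about $t_0$.

From now on let $t$ be a point of $\{\Phi\le1\}$ nearest to $t_0$. Then
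\[
\Phi(t)=1,\qquad |t-t_0|\ge e^L,\qquad|t|\le2|t_0|\le 2R+C.
\]
In particular $\psi_\rho(t)\ge1$ for all $\rho\in\cR$. Let $(n_i,\zeta_i)$, for $1\le i\le k$, be the pairs with $\psi_\rho(t)<2$, and denote their functions by $\psi_i$. Put $\lambda_i=2-\psi_i(t)$, and order the pairs so that $1\ge\lambda_1\ge\dots\ge\lambda_k>0$.

\emph{Step 2: independence.} Lemma \ref{REL} applies to the list $m_1,\dots,m_j,n_1,\dots,n_k$ at any non-central place. It shows first that the $n_i$ are distinct. We have
\[
e^{-\Lambda}/w_{n_i}\le\Psi_t(\zeta_i)<2e^{-\Lambda}/w_{n_i},\qquad\Psi_t(z_i)\le Ce^{3R}/F(R).
\]
Suppose that the list were dependent. The relation from Lemma \ref{REL} would involve some $n_i$. Among those involved, take the one of least weight. Measured by $\Psi_t$, its lift is at least $e^\Lambda/2$ times as large as every other lift in the relation, which is impossible. So the list is independent. In particular $j+k\le d$, and $\lambda_1\ge1/d$ since $\sum\lambda_i^3=1$.

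\emph{Step 3: the second derivative.} For non-central $v$ put $a_{i,v}=e^\Lambda w_{n_i}|\zeta_{i,v}|e^{t_v}\in[0,2]$. The derivatives at $t$ in a direction $\xi\in W$ are
\[
\partial_\xi\psi_i=\sum_va_{i,v}\xi_v,\qquad\partial_\xi^2\psi_i=\sum_va_{i,v}\xi_v^2 .
\]
On the sphere about $t_0$ through $t$, the function $\Phi$ has a minimum at $t$. Hence for every unit vector $\xi\in W$ orthogonal to $t-t_0$ we have $\partial_\xi\Phi=0$ and $\partial_\xi^2\Phi\ge-|\nabla\Phi|/|t-t_0|\ge-Ce^{-L}$. Explicitly,
\begin{equation}\label{hess}
\sum_i\lambda_i^2\,\partial_\xi\psi_i=0,\qquad\sum_i\lambda_i^2\sum_va_{i,v}\xi_v^2\le2\sum_i\lambda_i(\partial_\xi\psi_i)^2+Ce^{-L}.
\end{equation}
Let $l\ge1$ be the largest index with $\lambda_l\ge L^{-4^l}$. Put $\eta=L^{-4^{l+1}}$, so that $\lambda_i\le\eta$ for $i>l$. The space
\[
\Xi=\{\xi\in W:\ \xi\perp t-t_0,\ \ \partial_\xi\psi_i=0\text{ for }2\le i\le l\}
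\]
has codimension at most $l$ in $W$. For a unit vector $\xi\in\Xi$, the first part of \eqref{hess} gives $|\partial_\xi\psi_1|\le C\eta$. The right side of the second part is then at most $C\eta$. Therefore
\begin{equation}\label{flatness}
a_{i,v}\xi_v^2\le C\eta/\lambda_l^2\le CL^{-8}\qquad(i\le l).
\end{equation}

Let $E$ be the set of non-central places $v$ with $a_{i,v}>1/L$ for some $i\le l$. Put $W'=\{\xi\in W:\xi_v=0\text{ for }v\in E\}$. There are only finitely many possibilities for $W$ and $E$. So by \eqref{flatness}, each unit vector of $\Xi$ is within $CL^{-3}<1$ of $W'$. The orthogonal projection $\Xi\to W'$ is therefore injective. With $j'=j+l\le d$ we get
\[
\dim W'\ge\dim W-l\ge r-j'\ge1 .
\]
Thus $W'$ is a flat of codimension at most $j'$. The last inequality uses $r\ge d+1$.

\emph{Step 4: the new corner.} Let $\gamma$ be a rounding of $t$. Then $\gamma\sim W$ and $h(\gamma)\le3R$. Let $0<|m|\le H_0$ and let $\zeta$ be any lift of $m\cdot y$. Either some central component of $\zeta$ exceeds $e^{-\Lambda}$, or $(m,\zeta)\in\cR$ and $\psi_{(m,\zeta)}(t)\ge1$. In both cases $|\gamma\zeta|\ge\exp(-\Lambda^C)$. Hence $\Delta(\gamma y)>1/F(\Lambda)$, and in particular $|\gamma\zeta_1|>1/F(\Lambda)$.

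Take the vectors $m_1,\dots,m_j,n_1,\dots,n_l$ with the lifts $\gamma z_i$ and $\gamma\zeta_i$. These lifts have size at most $C\Lambda$. Moreover $\nc{\gamma z_i}{W'}\le e^{3R}/F(R)$, and $\nc{\gamma\zeta_i}{W'}\le Ce^{-\Lambda}/L$ by the definition of $E$. Both bounds are at most $1/L$. So $\gamma y$ is a $(j',F(\Lambda),L)$-corner with flat $W'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{CORNER}]
We use downward induction on $j$, starting from Lemma \ref{BASE}. Let $j<d$ and $k=k_{j+1}$, so that $k_j=3k+4$. Write $\Lambda_i=F^i(\Lambda)$ and $R=\Lambda_{3k+3}$. Then $y$ is an $F(R)$-avoiding $(j,\Lambda,F(R))$-corner, and its flat $W$ has dimension at least $r-j\ge2$. Every point $\gamma y$ with $h(\gamma)\le3R$ is $R$-avoiding.

Suppose that $\Delta(y)>1/\Lambda$. Choose a standard basis vector $m$ outside the span of $m_1,\dots,m_j$. Apply Lemma \ref{ONE} to $m\cdot y$, with parameters $\Lambda_{2k+2}$ and $R$.

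In case (a), adjoining the vector $qm$ shows that $y$ is a $(j+1,\Lambda_{2k+3},\Lambda_{3k+3})$-corner. By induction $\Delta(y)\le1/\Lambda_{2k+3}$, a contradiction.

In case (b), let $\gamma_0$ be the multiplier provided. Adjoining $m$ shows that $\gamma_0y$ is a $(j+1,\Lambda_{k+2},\Lambda_{2k+2})$-corner. By induction $\Delta(\gamma_0y)\le1/\Lambda_{k+2}$. Now Lemma \ref{MAXP}, with $\Lambda_{k+1}$ as its parameter $L$, gives a $(j',\Lambda_1,\Lambda_{k+1})$-corner $\gamma y$ with $j'>j$ and $\Delta(\gamma y)>1/\Lambda_1$. Since $k_{j'}\le k$, this again contradicts the inductive hypothesis.
\end{proof}

\section{A fixed point argument and the final step}\label{S:final}

Let $\cC\subset V$ be the convex cone spanned by the vectors $[s]$ with $s\in S$. For $T>0$ put
\[
\Omega_T=\{t\in\cC:t_\infty\le T\}.
\]
This is a compact convex polytope with non-empty interior. The hypothesis $\tau(S)\ge d$ enters only through the following property.
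\begin{equation}\label{neighbour}
\text{Any $d$ of the coordinates $t_v$ attain their maxima on $\Omega_T$ at a common point.}
\end{equation}
Indeed, for a prime $p$ the maximum of $t_p$ is $0$. So the origin will do if all $d$ places are primes. Otherwise at most $d-1$ of them are primes. Some $s>1$ in $S$ is divisible by none of these, and we take $T[s]/\log s$.

The next lemma is in the spirit of the covering theorems of Lebesgue and of Knaster, Kuratowski and Mazurkiewicz.

\begin{lma}\label{COVER}
Let $\Omega$ be a translate of $\Omega_T$ in $V$ and let $y\in X^d$. Suppose that every $t\in\Omega$ has a rounding $\gamma$ with $\Delta_\Lambda(\gamma y)\le1/F(\Lambda)$. Then there are a vector $0<|m|\le\Lambda$ and a lift $\zeta$ of $m\cdot y$ such that $|\zeta|_t\le1$ for all $t\in\Omega$.
\end{lma}

\begin{proof}
Suppose not. Let $\cR$ be the finite set of pairs $\rho=(m,\zeta)$, where $0<|m|\le\Lambda$ and $\zeta$ is a lift of $m\cdot y$ with $|\zeta|_t\le1$ for some $t\in\Omega$. For each $\rho$ there is a place $v$ such that $|\zeta_v|e^{t_v}>1$ somewhere on $\Omega$. Let $\Omega^\rho$ be the face of $\Omega$ on which this coordinate $t_v$ is maximal. Then $|\zeta|_t>1$ on $\Omega^\rho$.

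For $t\in\Omega$ let $I(t)$ be the set of pairs in $\cR$ that minimise $w_m|\zeta|_t$. The minimum is positive, and by hypothesis it is at most $\exp(\Lambda^C)/F(\Lambda)\le e^{-\Lambda}$. Hence
\begin{equation}\label{notin}
t\notin\Omega^\rho\qquad(\rho\in I(t)).
\end{equation}
By Lemma \ref{REL} the pairs in $I(t)$ have distinct vectors $m$. Their sizes $|\zeta|_t$ therefore differ by factors of at least $e^\Lambda$. By Lemma \ref{REL} again, the vectors are linearly independent. So $\#I(t)\le d$, and by \eqref{neighbour} we can choose a point $g(t)\in\bigcap_{\rho\in I(t)}\Omega^\rho$.

Each $t$ has a neighbourhood in $\Omega$ on which $I(\cdot)\subset I(t)$. Cover $\Omega$ by finitely many of these neighbourhoods, belonging to points $t_1,\dots,t_n$. Take a subordinate partition of unity $\omega_1,\dots,\omega_n$, and define a continuous map $G:\Omega\to\Omega$ by
\[
G(t)=\sum_i\omega_i(t)g(t_i).
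\]
Let $\rho\in I(t)$. Whenever $\omega_i(t)>0$ we have $\rho\in I(t_i)$, and so $g(t_i)\in\Omega^\rho$. By convexity $G(t)\in\Omega^\rho$, and \eqref{notin} gives $G(t)\ne t$. This contradicts Brouwer's fixed point theorem.
\end{proof}

We can now pass from corners to arbitrary avoiding points.

\begin{lma}\label{LOCAL}
Put $k=k_1=3^d-2$ and $H_1=F^{k+4}(H_0)$. If $R\ge H_1$ and $y\in X^d$ is $8R$-avoiding, then $\Delta_{H_1}(y)\le e^{-cR}$.
\end{lma}

\begin{proof}
Apply Lemma \ref{ONE} to the first coordinate of $y$, with the flat $V$ and parameters $F^{k+3}(H_0)$ and $R$. No place is central for $V$, so in case (a) we are done. In case (b) there is $\gamma_0$ with $h(\gamma_0)\le R$ and $\Delta(\gamma_0y)\le1/F^{k+3}(H_0)$.

We claim that $\Delta(\beta y)\le1/F(H_0)$ whenever $h(\beta)\le R$. If not, apply Lemma \ref{MAXP} with $j=0$ to the point $\beta y$ and the multiplier $\gamma_0/\beta$. Take $\Lambda=F(H_0)$, $L=F^{k+2}(H_0)$, and $2R$ in place of $R$. We obtain a $(j',F^2(H_0),F^{k+2}(H_0))$-corner $\gamma\beta y$ with $j'\ge1$ and $\Delta(\gamma\beta y)>1/F^2(H_0)$. It is $R$-avoiding, since $h(\gamma\beta)\le7R$. This contradicts Proposition \ref{CORNER}.

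Choose a translate $\Omega$ of some $\Omega_T$ that lies between the balls of radii $cR$ and $R/2$ about the origin. Lemma \ref{COVER} with $\Lambda=H_0$ gives a vector $0<|m|\le H_0$ and a lift $\zeta$ of $m\cdot y$ with $|\zeta|_t\le1$ on $\Omega$. Every coordinate $t_v$ has maximum at least $cR$ on $\Omega$, so $|\zeta|\le e^{-cR}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{EFF}]
There is $s_0\in S$ such that $s_0\gamma\in S$ for all $\gamma\in\Gamma$ with $[\gamma]\in\cC$. Indeed, write $[\gamma]$ as a non-negative combination of the generators and take integer parts. This shows that $\gamma=s\beta$, with $s\in S$ and $\beta$ in a fixed finite subset of $\Gamma$. Each such $\beta$ is a quotient of two elements of $S$, and we let $s_0$ be the product of the denominators.

Suppose that $\{sx:s\in S,\ s\le N\}$ misses the open $\epsilon$-ball about $x_*$. Choose $y\in X^d$ with $\Pi(y)=x$, and put $R=F(H_1)$. Since $K_{d-1}+3^d+5\le K_d$, we have
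\[
F(R)=F^{K_{d-1}+3^d+5}(1/\epsilon)\le H .
\]
Fix $t^*$ such that $\cC$ contains the ball of radius $9$ about $t^*$, and put $\Omega=Rt^*+\Omega_T$. If $[\gamma]$ is within $8R+C_0$ of $\Omega$, then $[\gamma/s_0]\in\cC$. Hence $\gamma\in S$, and also $\log\gamma\le T+C_6R$. We take $T=\log N-C_6R$. We may assume that $T>0$, since otherwise $N\le H$ and the second alternative of the theorem is trivial.

It follows that $\gamma y$ is $8R$-avoiding for every rounding $\gamma$ of a point of $\Omega$. By Lemma \ref{LOCAL}, $\Delta_{H_1}(\gamma y)\le e^{-cR}\le1/F(H_1)$. Lemma \ref{COVER} with $\Lambda=H_1$ now gives a vector $0<|m|\le H_1$ and a lift $\zeta$ of $m\cdot y$ with $|\zeta|_t\le1$ on $\Omega$. In particular
\[
|\zeta_\infty|\le e^{-T},\qquad|\zeta_p|\le e^{CR}\quad(p\in P).
\]
Choose a positive integer $q\le e^{CR}$ with $q\zeta_p\in\Z_p$ for all $p\in P$. Then $qm\cdot x=\Pi(q\zeta)=q\zeta_\infty$ in $\T$. Hence
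\[
0<|qm|\le e^{CR}\le H,\qquad\|qm\cdot x\|\le e^{CR}/N\le H/N .
\]
This completes the induction on $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
We saw in Section \ref{S:neg} that (i) implies (ii). Assume (ii), and let $A\ne\T^d$ be closed and invariant. Then $A$ misses a ball of some radius $\epsilon<\epsilon_0$. Letting $N\to\infty$ in Theorem \ref{EFF}, we see that each $x\in A$ satisfies $m\cdot x=0$ for some $0<|m|\le H$. This is (iii). Finally, (iii) applied to an orbit closure gives (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR1}]
Take $\epsilon=2/\log^{(K)}N$. Then $H=N^{o(1)}$, so $aH^{-b}>H/N$ for large $N$. This rules out the second alternative in Theorem \ref{EFF}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR2}]
We use induction on $d$, the case $d=0$ being trivial. We may assume that $A\ne\T^d$. By Theorem \ref{MAIN}, $A$ lies in a finite union of sets $\theta_i+T_i$, where $\theta_i$ is rational and $T_i$ is a subtorus of dimension $d-1$.

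Choose $s_0\in S$ such that the orders of the points $s_0\theta_i$ have no prime factor in $P$. Then choose $n\geq1$ such that $S'=\{s^n:s\in S\}$ fixes all these points. The semigroup $S'$ has the same rank and covering number as $S$. The sets $A_i=(s_0A-s_0\theta_i)\cap T_i$ are closed and $S'$-invariant, and $s_0A=\bigcup_i(s_0\theta_i+A_i)$. By induction there are $s_i\in S'$ such that each $s_iA_i$ has the required form. We take $s=s_0\prod_is_i$.
\end{proof}

\end{document}
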